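\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}{Definition}

\begin{document}
\sloppy
\title[Gap Theorem in a Half-Plane]{Gap Theorem for Arbitrary Closed Sets in a Half-Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the gap characteristic of any closed subset of a half-plane, and the exponential type of any finite measure there, in terms of extremal polynomials on long systems of intervals. The formulas involve no energy condition and no choice of a subsequence, and are new already on the real line. The only deep ingredient of the proof is the Beurling--Malliavin multiplier theorem.
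\end{abstract}

\maketitle

\section{Introduction and main results}

For a closed set $X\subset\R$ let $G(X)$ be the supremum of those $a$ for which $X$ carries a non-zero finite complex measure whose Fourier transform vanishes on $[-a,a]$. The gap problem asks for a formula for this {\it gap characteristic}.

A system of disjoint bounded intervals $I\subset\R$ is {\it long} if
$$
\sum_I\frac{|I|^2}{1+\dist^2(0,I)}=\infty,
$$
and {\it short} otherwise. The {\it lower Beurling--Malliavin density} $D_{BM}(\Lambda)$ of a discrete set $\Lambda$ is the infimum of $d>0$ for which there is a long system with
$$
\#\{\lambda\in\Lambda:\Re\lambda\in I\}\le d|I|
$$
for all its intervals (see \cite{bm2}, and \cite{p1} for equivalent definitions). M.~Mitkovski and A.~Poltoratski \cite{mp} solved the problem for {\it separated} sets, that is, sets whose points are at mutual distances bounded away from zero.

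\begin{theorem}\label{mpth}
If $\Lambda\subset\R$ is separated, then $G(\Lambda)=\pi D_{BM}(\Lambda)$.
\end{theorem}

For a general closed $X\subset\R$, Poltoratski \cite{p1} proved that $G(X)/\pi$ is the supremum of $d$ such that $X$ contains a {\it $d$-uniform sequence}. Such a sequence has density $d$ on a short partition of $\R$ and makes a certain series of Coulomb energies converge (see Section \ref{s5}). His solution of the type problem \cite{p2,p3} rests on the same notion; see \cite{p4} for a recent account. A.~Baranov, Yu.~Belov and A.~Ulanovskii \cite{bbu} deduced Theorem \ref{mpth} from the Beurling--Malliavin completeness theorem. They asked whether the general formula also follows directly from the classical theory.

We show that Theorem \ref{mpth} remains true for all closed sets, once the counting of points is replaced by an extremal problem for polynomials. Moreover, the sets need not be real.

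We write $z=x+iy$. A measure $\mu$ on $\C$ {\it has gap $a>0$} if
$$
\int e^{a|y|}\,d|\mu|(z)<\infty\qquad\text{and}\qquad \hat\mu(t):=\int e^{itz}\,d\mu(z)=0,\quad |t|\le a.
$$
We call $\mu$ {\it trivial} if it is carried by $\{y\ge0\}$ and $\hat\mu=0$ on $[0,\infty)$; an example is $dz$ on a circle in the upper half-plane. For a closed set $X\subset\C$ put
$$
G(X)=\sup\{a: X\text{ carries a non-trivial measure with gap }a\},
$$
where $\sup\emptyset=0$. For real $X$ this is the previous definition, because a non-zero measure on $\R$ and its complex conjugate cannot both be trivial. On a set without finite accumulation points only the zero measure is trivial. If $X\subset\{y\ge0\}$, then $2G(X)$ is the supremum of $T$ such that the transform of some finite measure on $X$ vanishes on $[0,T]$ but not on $[0,\infty)$.

For an interval $I$ put $Q_I=\{x+iy: x\in I,\ |y|\le|I|\}$. Fix a constant $c>0$.

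\begin{definition}\label{thin}
An interval $I$ is {\it $d$-thin} for $X$ if there is a monic polynomial $P$ of degree $N=[d|I|]$ such that
$$
|P(z)|\le(c|I|)^N,\qquad z\in X\cap Q_I .
$$
We denote by $D(X)$ the infimum of $d>0$ for which there is a long system of $d$-thin intervals ($\inf\emptyset=\infty$).
\end{definition}

The definition of $D_{BM}$ corresponds to asking that $P$ vanish on $X\cap Q_I$. Our main result is

\begin{theorem}\label{main}
Let $X\subset\C$ be a closed set which lies in $\{y\ge0\}$ or, more generally, satisfies
\begin{equation}\label{bl}
\sum_{z\in X,\ y<0}\frac{|y|}{1+|z|^2}<\infty .
\end{equation}
Then for every $0<c\le1/(2e)$
$$
G(X)=\pi D(X).
$$
More precisely, a long system of $d$-thin intervals exists if $\pi d>G(X)$, and does not exist if $\pi d<G(X)$.
\end{theorem}

The range of $c$ is optimal: for every $c>1/(2e)$ the formula fails for $X=\Z$.

The same argument solves the type problem. Let $\sigma$ be a finite positive measure on $\{y\ge0\}$ and $1\le p<\infty$. The {\it type} $T_p(\sigma)$ is the infimum of $a>0$ such that the closed span of $\{e^{itz}:0\le t\le2a\}$ in $L^p(\sigma)$ contains $e^{itz}$ for all $t\ge0$. For $\sigma$ on $\R$ this is the classical type, the infimum of $a$ such that $\{e^{itx}:|t|\le a\}$ is complete in $L^p(\sigma)$; see \cite{bs,p2} for its history. Define $d$-thin intervals for $\sigma$, and the number $D_p(\sigma)$, as in Definition \ref{thin} but with the inequality
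$$
\Big(\int_{Q_I}|P|^p\,d\sigma\Big)^{1/p}\le(c|I|)^N .
$$

\begin{theorem}\label{type}
For every $0<c\le1/(2e)$ we have $T_p(\sigma)=\pi D_p(\sigma)$.
\end{theorem}

For $p=2$ the best $P$ is the monic orthogonal polynomial. Thus the type of a measure on $\R$ is read off from the norm of one orthogonal polynomial for each restriction $\sigma|_I$.

Theorem \ref{main} extends Theorem \ref{mpth} to strips and contains the formula of \cite{p1}.

\begin{corollary}\label{cor}
$(i)$ If $\Lambda$ is a separated subset of a horizontal strip, then $G(\Lambda)=\pi D_{BM}(\Lambda)$.

$(ii)$ {\rm(Poltoratski)} If $X\subset\R$ is closed, then $G(X)/\pi$ is the supremum of $d$ such that $X$ contains a $d$-uniform sequence.
\end{corollary}

Our proofs use only elementary function theory and the classical multiplier theorem, so part (ii) answers the question from \cite{bbu}. Part (i) is sharp: it fails in any region $0\le y\le\varphi(|x|)$ with $\varphi\uparrow\infty$.

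One would like to drop \eqref{bl} altogether, but then Theorem \ref{main} is false. We do not know a formula for sets which violate the Blaschke condition in both half-planes. The three counterexamples just mentioned are given in Section \ref{s6}.

\section{Proof of Theorems \ref{main} and \ref{type}}

We treat both theorems at once. Below, $\|u\|$ is either $\sup_X|u|$ or the norm in $L^p(\sigma)$; in the second case $X=\supp\sigma$. In both cases $I$ is $d$-thin if $\|P\one_{Q_I}\|\le(c|I|)^N$ for some monic $P$ of degree $N=[d|I|]$. We call $I$ {\it proper} if $1\le|I|\le\dist(0,I)$. Let $PW_a$ be the space of functions $\int_{-a}^a v(t)e^{itz}dt$ with $v\in L^2(-a,a)$, and let $\mathcal S_a$ be its subspace corresponding to $v\in C_c^\infty(-a,a)$.

The theorems follow from two propositions. The first says that a gap leaves room for only a few thin intervals.

\begin{proposition}\label{p1}
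Assume that $X$ satisfies \eqref{bl} and carries a non-trivial measure $\mu$ with gap $a$ such that
\begin{equation}\label{dual}
\int|u|e^{a|y|}\,d|\mu|\le C\|u\|
\end{equation}
for all bounded Borel functions $u$. If $\pi d<a$ and $c\le1/(2e)$, then every system of disjoint $d$-thin intervals is short.
\end{proposition}

The second is a converse. It needs no restriction on $X$ or $c$.

\begin{proposition}\label{p2}
Assume that every system of disjoint proper $d$-thin intervals is short, and let $0<a<\pi d$. Then for all $w\in\C\setminus X$ outside a countable set
$$
\inf_{\phi\in\mathcal S_a}\Big\|\Big(\frac1{z-w}-\phi(z)\Big)e^{-a|y|}\Big\|>0 .
$$
\end{proposition}

These are proved in Sections \ref{s3} and \ref{s4}. We will use the Cauchy transform $\mathcal C\mu(w)=\int(z-w)^{-1}d\mu(z)$. Under \eqref{bl} it is meromorphic in the lower half-plane, with poles at the atoms of $\mu$. If $\mu$ is carried by $\{y\ge0\}$, it equals $-i\int_0^\infty\hat\mu(t)e^{-itw}dt$ there. So $\mu$ is trivial if and only if $\mathcal C\mu\equiv0$ in the lower half-plane.

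\begin{proof}[Proof of Theorems \ref{main} and \ref{type}]
Let $G$ be the supremum of $a$ for which $X$ carries a non-trivial measure with gap $a$ satisfying \eqref{dual}. For the sup-norm \eqref{dual} is automatic, so $G=G(X)$. For the norm of $L^p(\sigma)$ it means that $\mu=fe^{iaz}\sigma$ with $f\in L^q(\sigma)$, $1/p+1/q=1$, so $G=T_p(\sigma)$ by duality.

If $\pi d<G$, there is no long system of $d$-thin intervals, by Proposition \ref{p1}.

Conversely, assume that there is no long system of proper $d$-thin intervals, and let $0<a<\pi d$. Take $w\notin X$ with $\Im w<0$ as in Proposition \ref{p2}, and apply the Hahn--Banach theorem in $C_0(X)$ or in $L^p(\sigma)$. We get a measure $\mu$ on $X$ which satisfies \eqref{dual}, annihilates $\mathcal S_a$, and has $\mathcal C\mu(w)\ne0$. This measure is non-trivial and has gap $a$. Hence $G\ge\pi d$.
\end{proof}

Note that for $\pi d>G$ we have obtained a long system of {\it proper} $d$-thin intervals.

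\section{Proof of Proposition \ref{p1}}\label{s3}

By a {\it majorant} we mean a Lipschitz function $\omega\ge1$ on $\R$ with
$$
\int_\R\frac{\omega(x)}{1+x^2}\,dx<\infty .
$$
Every majorant is $o(|x|)$ at infinity. We say that a proper interval $I$ has {\it rank $k$} if $2^k\le\dist(0,I)<2^{k+1}$; then $I\subset\{2^k\le|x|<2^{k+2}\}$. The centre of $I$ is denoted by $x_I$. We begin with a standard covering lemma.

\begin{lemma}\label{cover}
Let $\mathcal F$ be a family of proper intervals in which every disjoint subsystem is short, and let $A\ge1$. There is a majorant $\omega$ with Lipschitz constant at most $1/A$ such that $\omega(x)>|I|$ whenever $I\in\mathcal F$ and $\dist(x,I)\le A|I|$.
\end{lemma}

\begin{proof}
Put $\omega(x)=1+\sup_{I\in\mathcal F}\big(2|I|-\dist(x,I)/A\big)^+$. Only its finiteness and integrability need proof. By Vitali's lemma, in each rank we can select disjoint intervals $J\in\mathcal F$ so that every $I\in\mathcal F$ of this rank meets a selected $J$ with $|I|\le2|J|$. The selected intervals of even rank are disjoint, and so are those of odd rank. Hence $\sum_J|J|^2/(1+\dist^2(0,J))<\infty$, and in particular $|J|=o(\dist(0,J))$. Therefore the right-hand side of
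$$
\omega(x)\le1+\sum_J4|J|\,\one_{\{\dist(x,J)\le(4A+2)|J|\}}
$$
is a locally finite sum, integrable with respect to $dx/(1+x^2)$.
\end{proof}

The next lemma is a form of Beurling's minimum principle \cite{b}. We include a proof, which is a quasiadditivity argument of a known kind (cf.\ \cite{ab}).

\begin{lemma}\label{beur}
Let $h\ge0$ and $\int h(t)(1+t^2)^{-1}dt<\infty$. Put
$$
\rho(t,J)=|t-x_J|+|J|,\qquad \tau(J)=\int_\R\frac{h(t)\,dt}{\rho(t,J)^2}.
$$
Every system of disjoint proper intervals with $\tau(J)>1$ is short.
\end{lemma}

\begin{proof}
Let $\mathcal J$ be the finite set of intervals of rank $k$ in the system, and let $E_k=\{2^{k-1}\le|t|\le2^{k+3}\}$. For $J\in\mathcal J$ the complement of $E_k$ contributes to $\tau(J)$ at most $9\int h(t)(|t|+2^k)^{-2}dt$, which tends to zero. So for large $k$
\begin{equation}\label{half}
\int_{E_k}\frac{h(t)\,dt}{\rho(t,J)^2}\ge\frac12,\qquad J\in\mathcal J.
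\end{equation}
Put $\rho(I,J)=|x_I-x_J|+|I|+|J|$ and $U(J)=\sum_{I\in\mathcal J}|I|^2/\rho(I,J)^2$. Since the intervals are disjoint,
$$
\sum_{I:\,|I|\le|J|}\frac{|I|^2}{\rho(I,J)^2}\le|J|\int_\R\frac{dt}{\rho(t,J)^2}=2 .
$$
By symmetry, $\sum_{\mathcal J}|J|^2U(J)\le4\sum_{\mathcal J}|J|^2$. Hence the set $\mathcal J'=\{J\in\mathcal J: U(J)\le8\}$ carries at least half of the sum $\sum_{\mathcal J}|J|^2$.

Given $t$, let $J_0$ minimize $\rho(t,\cdot)$ on $\mathcal J'$. Then $\rho(J,J_0)\le2\rho(t,J)$ for $J\in\mathcal J'$, whence
$$
\sum_{J\in\mathcal J'}\frac{|J|^2}{\rho(t,J)^2}\le4U(J_0)\le32 .
$$
Together with \eqref{half} this gives $\sum_{\mathcal J}|J|^2\le128\int_{E_k}h$. It remains to divide by $4^k$ and sum over $k$.
\end{proof}

We now turn a measure with a gap into a sampling inequality. The identity used below is classical in weighted approximation, and Lipschitz majorants for functions of Cartwright class appear in Koosis' work on the multiplier theorem; see \cite{koo}.

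\begin{lemma}\label{maj}
Let $X$ satisfy \eqref{bl}, and let $\mu$ be a non-trivial measure on $X$ with gap $a$. There is a majorant $\omega$ such that
$$
|g(x)|\le e^{\omega(x)}\int|g|\,d|\mu|,\qquad g\in PW_a,\ x\in\R .
$$
\end{lemma}

\begin{proof}
The measure $\mu$ annihilates $PW_a$, and $(g(z)-g(w))/(z-w)$ belongs to $PW_a$ as a function of $z$. So $g(w)\,\mathcal C\mu(w)=\mathcal C(g\mu)(w)$ for $w\notin X$.

Let $B$ be the Blaschke product in the lower half-plane with zeros $X\cap\{y<-1/2\}$. For $z\in X$ and $\Im w\le-1$ we have $|B(w)|\le2|z-w|$. Hence $\Phi=B\,\mathcal C\mu$ is bounded and analytic for $\Im w\le-1$, and $|g\Phi|\le2\int|g|\,d|\mu|$ there. Since $\Phi\not\equiv0$, the function $h(t)=\log^+(2/|\Phi(t-i)|)$ satisfies the assumption of Lemma \ref{beur}.

We may assume that $\int|g|\,d|\mu|\le1$. Then $\log|g(t-i)|\le h(t)$, and so
$$
\log|g(s+iv-i)|\le a|v|+\frac1\pi\int_\R\frac{|v|\,h(t)\,dt}{(t-s)^2+v^2},\qquad s,v\in\R,\ v\neq0 .
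$$
Let $J$ be an interval with centre $x$ and length $r\ge1$. For $|v|\le2r$,
$$
\int_{x-r}^{x+r}\frac{|v|\,ds}{(t-s)^2+v^2}\le\frac{36r^2}{\rho(t,J)^2}.
$$
Averaging the subharmonic function $\log|g|$ over the disc with centre $x$ and radius $r$, we get
$$
\log|g(x)|\le Cr(a+\tau(J)).
$$
By Lemma \ref{beur}, we may apply Lemma \ref{cover} to the family of all proper intervals with $\tau>1$. Let $\omega_0$ be the resulting majorant, and take $r=\omega_0(x)$. For large $|x|$ the interval $J$ is proper, so $\tau(J)\le1$. For the remaining $x$ the quantity $\tau(J)$ is bounded. Thus a multiple of $\omega_0$ is the required majorant.
\end{proof}

On the other hand, a thin interval produces a function which is very small on $X$.

\begin{lemma}\label{test}
Let $\pi d<a$ and $c\le1/(2e)$. There is $\kappa>0$ such that for every sufficiently long $d$-thin interval $I$ one can find $g\in PW_a$ with
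$$
\sup_I|g|\ge1,\qquad \big\|ge^{-a|y|}\big\|\le e^{-\kappa|I|}.
$$
\end{lemma}

\begin{proof}
1. Fix $0<\theta<d/1500$ with $\pi(d+\theta)<a$. Let $0<\eta<1/6$ be so small that $b:=\pi(d+\theta)/(1-3\eta)$ satisfies $b+\eta<a$; one more restriction on $\eta$ appears in step 3. The length $L=|I|$ is assumed large in terms of these parameters. Put
$$
N=[dL],\qquad n=[\theta L],\qquad M=[\eta^2L/e],\qquad \Gamma=(\pi/b)\Z,
$$
and let $P$ be the polynomial from the definition of a thin interval. The function
$$
\psi(z)=\frac{\sin bz}{bz}\Big(\frac{\sin(\eta z/M)}{\eta z/M}\Big)^M\in PW_a
$$
equals $1$ at the origin and vanishes on $\Gamma\setminus\{0\}$. We have $|\psi(z)|\le e^{(b+\eta)|y|}$ everywhere, and $|\psi(z)|\le e^{(b+\eta)|y|-M}$ for $|z|\ge\eta L$.

The interval of length $(1-2\eta)L$ concentric with $I$ contains distinct points $t_0,\dots,t_{N+n}$ of $\Gamma$. Put
$$
g(z)=\sum_{j=0}^{N+n}\alpha_j\psi(z-t_j).
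$$
Let $Y$ be the monic polynomial with simple zeros at the points of $\Gamma\setminus I$ within distance $L$ of $I$. Then $g/Y$ is entire for any $\alpha_j$. Divisibility of $g/Y$ by $P(z)(z-x_I)^n$ amounts to $N+n$ linear conditions, so we can achieve it with $\max|\alpha_j|=1$. As $g(t_j)=\alpha_j$, we get $\sup_I|g|\ge1$. Also $|g(z)|\le(N+n+1)e^{(b+\eta)|y|}$ everywhere, and
\begin{equation}\label{out}
|g(z)|e^{-a|y|}\le(N+n+1)e^{-M},\qquad z\notin Q_I .
\end{equation}

2. Let $z\in Q_I$ and $R=L/2$. We apply the sub-mean inequality, on the circle with centre $z$ and radius $R$, to the logarithm of the modulus of the entire function $g/(YP\,(\cdot-x_I)^n)$. On this circle the mean of $\log|w-\zeta|$ is $\log\max(R,|z-\zeta|)$, and the mean of $|\Im w|$ is
$$
|y|+\frac L\pi-\beta(y),\qquad\text{where}\quad\beta(y)=\frac1\pi\int_0^\pi\min(|y|,R\sin t)\,dt .
$$
Since $(b+\eta)L/\pi+\log(N+n+1)\le N+n+C\eta L$ with $C=C(d)$, we obtain
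\begin{equation}\label{jen}
\log\big(|g(z)|e^{-a|y|}\big)\le\log\frac{|P(z)|}{(L/2e)^N}+n\log\frac{2e|z-x_I|}{L}-V(z)+C\eta L,
\end{equation}
where
$$
V(z)=(b+\eta)\beta(y)+\sum_{Y(s)=0}\log^+\frac R{|z-s|}\ \ge0 .
$$

3. We claim that on $Q_I$
\begin{equation}\label{gain}
n\log\frac{2e|z-x_I|}{L}-V(z)\le-\frac{\theta L}2 .
\end{equation}
If $|z-x_I|\le L/10$, this follows from $\log(e/5)<-0.6$. Otherwise the first term is at most $2\theta L$, and it suffices to check that $V(z)\ge dL/500$.

If $|y|\ge L/20$, then $\beta(y)\ge L/(10\pi)$, so $V(z)\ge dL/10$. If $|y|<L/20$, then $|x-x_I|>L/12$. The open segment of length $L/24$ which adjoins $I$ from outside, at the end nearer to $x$, contains at least $dL/24-1$ zeros of $Y$. All of them lie within $0.47L$ of $z$. So $V(z)\ge(dL/24-1)\log(50/47)\ge dL/500$, and \eqref{gain} is proved.

Choose $\eta$ so that $C\eta\le\theta/4$ in \eqref{jen}. Since $\|P\one_{Q_I}\|\le(L/2e)^N$, the estimates \eqref{out}--\eqref{gain} give
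$$
\big\|ge^{-a|y|}\big\|\le e^{-\theta L/4}+(N+n+1)e^{-M}\|1\|\le e^{-\kappa L}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
Disjoint intervals of bounded length form a short system, so we may assume that all our intervals are sufficiently long. By Lemmas \ref{maj} and \ref{test} and by \eqref{dual}, each of them contains a point $t$ with $1\le Ce^{\omega(t)-\kappa|I|}$, and so $\omega(t)\ge\kappa|I|/2$. Since $\omega(t)=o(|t|)$, all but finitely many of the intervals are proper. Since $\omega$ is Lipschitz, $\int_I\omega\ge\kappa'|I|^2$ with some fixed $\kappa'>0$. Hence, for the proper ones,
$$
\frac{|I|^2}{1+\dist^2(0,I)}\le\frac4{\kappa'}\int_I\frac{\omega(x)}{1+x^2}\,dx,
$$
and the system is short.
\end{proof}

\section{Proof of Proposition \ref{p2}}\label{s4}

We need the Beurling--Malliavin multiplier theorem \cite{bm1} (see also \cite{koo}) in its Lipschitz form.

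\begin{theorem}\label{bm}
For every majorant $\omega$ and every $\eps>0$ there is an entire function $m\not\equiv0$ of exponential type at most $\eps$ such that $|m|\le e^{-\omega}$ on $\R$.
\end{theorem}

The rest of the argument is local. As in Beurling's sampling theorem, we look at a bounded function near a point where it almost attains its maximum.

\begin{lemma}\label{loc}
Assume that every system of disjoint proper $d$-thin intervals is short, and let $0<b<\pi d$. There are a majorant $\omega(x)\ge\log(e+|x|)$ and constants $K,C$ with the following property. For $x_0\in\R$ put
$$
L=\omega(x_0),\qquad R=(K+1)L,\qquad \Omega=\{z:|z-x_0|\le R\}.
$$
Then $\omega(t)\ge L/2$ for $|t-x_0|\le2R$, and
$$
\|f\one_\Omega\|\ge e^{-CL}
$$
for every entire function $f$ such that $|f(z)|\le e^{b|y|}$ in $\C$ and $|f(x_0)|\ge1/2$.
\end{lemma}

\begin{proof}
1. Take $0<\delta<1/4$ with $d_1:=(1-2\delta)d>b/\pi$. Since $\sum_{k=1}^K\log\frac{K+1}{k+1}=K-O(\log K)$, we can fix an integer $K$ with
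\begin{equation}\label{K}
d_1\Big(2\sum_{k=1}^K\log\frac{K+1}{k+1}-3\log(K+1)\Big)>\frac{2b}\pi(K+1)+1 .
\end{equation}
Let $\omega_0$ be given by Lemma \ref{cover} for the proper $d$-thin intervals and $A=8(K+1)$. Put
$$
\omega(x)=2\max\{\omega_0(x),\log(A+|x|)\}.
$$
Its Lipschitz constant is at most $2/A$, so $\omega(t)\ge L/2$ for $|t-x_0|\le2R$.

2. For $1\le k\le K$ let $J_k=(x_0+(k-1)L,x_0+kL)$, and let $J_{-k}$ be its reflection in $x_0$. Let $n_k$ be the number of zeros of $f$ in $Q_{J_k}$, counted with multiplicity. These zeros lie within $(|k|+1)L$ of $x_0$, so Jensen's formula in $\Omega$ gives
$$
\sum_{1\le|k|\le K}n_k\log\frac{K+1}{|k|+1}\le\frac{2bR}\pi+\log2 .
$$
At most three intervals $J_k$ meet $(-L,L)$. So by \eqref{K} there is $k$ with $\dist(0,J_k)\ge L$ and $n_k\le d_1L$.

Let $J$ be the interval of length $(1-2\delta)L$ concentric with $J_k$. It is proper, $|J|\ge\omega_0(x_0)$, and $\dist(x_0,J)\le A|J|$. By the choice of $\omega_0$, it is not $d$-thin. Also $n_k\le N:=[d|J|]$.

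3. Below, $C$ denotes various constants independent of $f$ and $x_0$. By Jensen's formula, $f$ has at most $CL$ zeros in the disc $|z-x_0|<2R$. Write $f=Bf_1$, where $B$ is the Blaschke product for this disc with these zeros. The function $f_1$ has no zeros in the disc, $|f_1|\le e^{2bR}$ there, and $|f_1(x_0)|\ge1/2$. By Harnack's inequality, $|f_1|\ge e^{-CL}$ on $\Omega$.

On $\Omega$ the Blaschke factor with zero $\zeta$ has modulus at least $|z-\zeta|/(3R)$. If $z\in Q_J$ and $\zeta\notin Q_{J_k}$, then $|z-\zeta|\ge\delta L$. Let $P_0$ be the monic polynomial whose zeros are the zeros of $f$ in $Q_{J_k}$. We conclude that
$$
|f(z)|\ge e^{-CL}L^{-n_k}|P_0(z)|,\qquad z\in Q_J .
$$
The monic polynomial $P(z)=P_0(z)(z-x_0)^{N-n_k}$ has degree $N\le dL$, and $|P|\le e^{CL}L^N|f|$ on $Q_J\subset\Omega$. As $J$ is not $d$-thin,
$$
(cL/2)^N\le(c|J|)^N<\|P\one_{Q_J}\|\le e^{CL}L^N\|f\one_\Omega\|.\qedhere
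$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Fix $b\in(a,\pi d)$, and let $\omega,K,C$ be as in Lemma \ref{loc}. Apply Theorem \ref{bm} with $\eps=b-a$ to the majorant $H\omega$, where $H$ is a large constant. Let $w\notin X$ be any point with $m(w)\ne0$. For $\phi\in\mathcal S_a$ put
$$
u(z)=\frac1{z-w}-\phi(z),\qquad F(z)=(z-w)u(z)m(z).
$$
The function $F$ is entire, of exponential type at most $b$, and bounded on $\R$, and $F(w)=m(w)$. Let $s=\sup_\R|F|$, so that $|F(z)|\le se^{b|y|}$. Choose $x_0$ with $|F(x_0)|\ge s/2$. By Lemma \ref{loc},
\begin{equation}\label{s}
s\le e^{CL}\|F\one_\Omega\|.
\end{equation}

For $z\in\Omega$ the interval $[x-R,x+R]$ has harmonic measure at least $1/2$ as seen from $z$, and $\omega\ge L/2$ on this interval. Hence $\log|m(z)|\le\eps|y|-HL/4$ on $\Omega$. Also $|z-w|\le(1+|w|)e^{C'L}$ on $\Omega$, with $C'=C'(K)$, because $L\ge\log(e+|x_0|)$. Thus
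$$
|F(z)|\le(1+|w|)\,e^{(C'+b(K+1)-H/4)L}\,|u(z)|e^{-a|y|},\qquad z\in\Omega\cap X .
$$
Take $H=4(C+C'+b(K+1))$, which does not depend on $w$, $\phi$ or $x_0$. Then \eqref{s} gives
$$
|m(w)|e^{-b|\Im w|}\le s\le(1+|w|)\big\|ue^{-a|y|}\big\| .
$$
The left-hand side is positive and independent of $\phi$.
\end{proof}

\section{Proof of Corollary \ref{cor}}\label{s5}

If $P$ is monic of degree $N$ and $z_0,\dots,z_N$ are distinct, then Lagrange's interpolation formula gives
\begin{equation}\label{lag}
\max_j|P(z_j)|\ge\frac1{N+1}\min_j\prod_{k\ne j}|z_j-z_k| .
\end{equation}
We will also use the fact that $c$ in Theorem \ref{main} may be taken as small as we wish.

\begin{proof}[Proof of $(i)$]
Condition \eqref{bl} clearly holds. An interval containing the real parts of at most $d|I|$ points of $\Lambda$ is $d$-thin, so $G(\Lambda)\le\pi D_{BM}(\Lambda)$.

There is $s>0$ such that every point of $\Lambda$ has at most $r/s$ other points within distance $r$, for all $r>0$. If $|I|$ is large and $I$ contains the real parts of more than $d|I|$ points, then \eqref{lag} gives
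$$
\max_{\Lambda\cap Q_I}|P|\ge\frac{s^NN!}{N+1}\ge\Big(\frac{sd|I|}{4e}\Big)^N,\qquad N=[d|I|].
$$
So $I$ is not $d$-thin if $c<sd/(4e)$. For $d<D_{BM}(\Lambda)$ and such $c$, every system of disjoint $d$-thin intervals is therefore short, whence $G(\Lambda)\ge\pi d$.
\end{proof}

We recall the definition from \cite{p2}. A discrete set $\Lambda\subset\R$ is {\it $d$-uniform} if there is a short partition of $\R$ into intervals $J$, with $|J|\to\infty$ at infinity, such that $\#(\Lambda\cap J)=(d+o(1))|J|$ and
$$
\sum_J\frac{E_J}{1+\dist^2(0,J)}<\infty,\qquad E_J=\sum_{\substack{\lambda,\lambda'\in\Lambda\cap J\\ \lambda\ne\lambda'}}\log\frac{|J|}{|\lambda-\lambda'|}.
$$
(The numerator in \cite{p2} differs from $E_J$ by $O(|J|\log|J|)$, which does not affect convergence.)

\begin{proof}[Proof of $(ii)$]
1. Let $0<\pi d<G(X)$. Apply Lemma \ref{cover} to the proper $d$-thin intervals, and increase the majorant so that $\omega\to\infty$. Starting from the origin in both directions, partition $\R$ into intervals $J$ whose length is the value of $\omega$ at the endpoint nearer to $0$. This partition is short, and all but finitely many $J$ are not $d$-thin.

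In each such $J$ choose $N+1$ points of $X$, $N=[d|J|]$, for which the product of mutual distances is at least half of its supremum. For each chosen $\lambda$,
$$
\prod_{\lambda'\ne\lambda}|\lambda-\lambda'|\ge\frac12\sup_{x\in X\cap J}\prod_{\lambda'\ne\lambda}|x-\lambda'|\ge\frac12(c|J|)^N .
$$
So $E_J=O(|J|^2)$, and the chosen points form a $d$-uniform sequence.

2. Conversely, let $\Lambda\subset X$ be $d$-uniform and $0<d'<d$. We show that for small $c$ every system of disjoint proper $d'$-thin intervals is short. This gives $G(X)\ge\pi d'$.

Fix a small $\delta>0$. From each sufficiently distant $J$ delete the $\lceil\delta d|J|\rceil$ leftmost and the $\lceil\delta d|J|\rceil$ rightmost points of $\Lambda$. Let $r_J$ be the distance from the remaining points to $\R\setminus J$. One of the two deleted groups lies in an interval of length $r_J$, so
\begin{equation}\label{rJ}
|J|^2\log(|J|/r_J)\le CE_J .
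\end{equation}

Consider a system of disjoint proper intervals $I$. Those which meet some $J$ with $|J|>\delta|I|$ form a short system, because the partition is short. Those with $\sum_{J\subset I}E_J>|I|^2$ form a short system by the energy condition. Let $I$ be any other interval, far from the origin. Put $L=|I|$ and $N=[d'L]$, and let $Z$ be the set of remaining points in all $J\subset I$. If $\delta$ is small, then $(1+\delta)(N+1)\le\#Z\le2dL$. We claim that
\begin{equation}\label{en}
\sum_{\lambda,\lambda'\in Z,\ \lambda\ne\lambda'}\log\frac L{|\lambda-\lambda'|}\le CL^2 .
\end{equation}

Pairs from the same $J$ contribute at most $\sum_{J\subset I}\big(E_J+C|J|^2\log(L/|J|)\big)\le CL^2$. Now let $\lambda\in J$ and $\lambda'\in J'\ne J$, where $|J'|\le|J|$, and let $s\in J$, $s'\in J'$ be arbitrary. The ratio $|s-s'|/|\lambda-\lambda'|$ is at most $3$ if $\dist(J,J')\ge|J|$, and at most $3|J|/r_J$ otherwise. For a given $J$, the intervals $J'$ of the latter kind have total length at most $4|J|$. So these pairs contribute at most
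$$
C\iint_{I\times I}\log\frac{3L}{|s-s'|}\,ds\,ds'+C\sum_{J\subset I}|J|^2\log\frac{|J|}{r_J}\le CL^2
$$
by \eqref{rJ}. This proves \eqref{en}.

All terms in \eqref{en} are non-negative. Hence, for a large constant $C_1$, at least $N+1$ points $\lambda\in Z$ satisfy $\sum_{\lambda'\ne\lambda}\log(L/|\lambda-\lambda'|)\le C_1L$. Applying \eqref{lag} to these points, we get $\max_Z|P|\ge L^Ne^{-C_1L}/(N+1)$ for every monic $P$ of degree $N$. So $I$ is not $d'$-thin if $c$ is small enough.
\end{proof}

\section{Sharpness of the results}\label{s6}

\begin{example}[the constant $1/(2e)$]
Let $X=\Z$, so that $G(X)=\pi$. Let $0<d<1$, $L=2^k$, $I=[L,2L)$ and $N=[dL]$. The monic discrete Chebyshev polynomial $P$ of degree $N$ for $I\cap\Z$ satisfies (see \cite[\S2.8]{sz})
$$
\sum_{x\in I\cap\Z}P(x)^2=\frac1{2N+1}\binom{2N}{N}^{-2}\prod_{j=-N}^N(L+j).
$$
Hence
$$
\limsup_{k\to\infty}\frac1L\max_{I\cap\Z}|P|^{1/N}\le\frac14\exp\Big(\frac1{2d}\int_{1-d}^{1+d}\log t\,dt\Big),
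$$
and the right-hand side tends to $1/(2e)$ as $d\to1$. So if $c>1/(2e)$, then for some $d<1$ all large dyadic intervals are $d$-thin, and $\pi D(\Z)<G(\Z)$.
\end{example}

\begin{example}[separated sets outside a strip]
Let $\varphi>0$ increase to infinity. Put $m_k=2^k$ and $H_k=\lceil e^{km_k}\rceil$. Choose multiples $\ell_k$ of $H_k^2$ so that the numbers $L_k=m_k\ell_k$ satisfy $L_{k+1}\ge2L_k$ and $\varphi(L_k)\ge H_k$. Split $I_k=[L_k,2L_k)$ into $m_k$ blocks $[s,s+\ell_k)$. Starting from $\Z$, replace the integers of each block by the $\ell_k$ points
$$
s+j+il,\qquad j,l\in\Z,\quad 0\le j<\ell_k/H_k,\quad 0\le l<H_k .
$$
We obtain a separated set $\Lambda\subset\{0\le y\le\varphi(|x|)\}$. The real parts have moved only within the blocks, and the blocks form a short system because $\sum1/m_k<\infty$. So $D_{BM}(\Lambda)=1$.

Fix any $d>0$, and put $N=[dL_k]$ and $n=[N/m_k]$. The polynomial $P(z)=(z-L_k)^{N-nm_k}\prod_s(z-s)^n$ satisfies
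$$
|P|\le(2L_k)^NH_k^{-n}\le(2e^{-k/2}L_k)^N\quad\text{on }\Lambda\cap Q_{I_k}
$$
for large $k$. So these $I_k$ are $d$-thin, and $G(\Lambda)=0$ by Theorem \ref{main}.
\end{example}

\begin{example}[condition \eqref{bl}]
The set $X=(1+i)\Z\cup(1-i)\Z$ is the zero set of
$$
F(z)=\cosh\pi z-\cos\pi z=2\sin\frac{\pi(1-i)z}2\,\sin\frac{\pi(1+i)z}2 .
$$
Let $\mu$ be the measure whose atoms are the residues of $z/F(z)$. At $n(1\pm i)$ they are $O(|n|e^{-\pi|n|})$. On the contours $\max(|x|,|y|)=k+1/2$ we have $|F|\ge C^{-1}e^{\pi k}$. Integrating $ze^{itz}/F(z)$ over these contours shows that $\mu$ has gap $a$ for every $a<\pi$. So $G(X)\ge\pi$. However, $X\cap Q_I=\emptyset$ whenever $|I|<\dist(0,I)$, and so $D(X)=0$.
\end{example}

\end{document}
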